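\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}

\title{Lazarsfeld's problem in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in every characteristic, a separable morphism from a flag variety
of Picard number one onto a smooth projective variety is an isomorphism unless
the target is a projective space. We also determine the smooth separable images
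of Picard number one of an arbitrary flag variety.
\end{abstract}

\maketitle

\section{Introduction}

Let $X=G/P$ be a flag variety over an algebraically closed field, and let
$f\colon X\to Y$ be a surjective morphism onto a smooth projective variety of
dimension $n\geq 1$. If $X$ has Picard number one there are two obvious
possibilities: $f$ is an isomorphism, or $Y\simeq\PP^n$. Lazarsfeld's problem
\cite{Laz84} asks whether these are the only ones. Over the complex numbers the
answer is positive:
\begin{itemize}
\item for $X\simeq\PP^n$ by Lazarsfeld \cite{Laz84};
\item for quadrics by Paranjape--Srinivas \cite{PS89} and Cho--Sato
\cite{CS94}, and for Hermitian symmetric spaces by Tsai \cite{Tsa93};
\item in general by Hwang and Mok \cite{HM99,HM04}. Lau \cite{Lau09} extended
their theorem to higher Picard number when $G$ is simple.
\end{itemize}

In positive characteristic the statement fails for inseparable morphisms, see
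Example \ref{ex:inseparable}. For separable morphisms it has been studied for
projective spaces \cite[V.3]{Kol96} and for quadrics \cite{PS89,CS94}. We know
of no result for any other flag variety, not even for the Grassmannian of lines
in $\PP^4$. The proofs of Hwang and Mok do not carry over, since they rest on
holomorphic differential systems and on the analytic continuation of local maps.
In this paper we settle the separable problem in all characteristics.

\begin{theorem}\label{thm:main}
Let $X$ be a flag variety of Picard number one over an algebraically closed
field. Let $f\colon X\to Y$ be a separable surjective morphism onto a smooth
projective variety of dimension $n\geq 1$. Then $f$ is an isomorphism or
$Y\simeq\PP^n$.
\end{theorem}

There is no restriction on the characteristic or on the type of $G$, and $f$ may
be wildly ramified. The condition on the Picard number is in fact only needed
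for the target:

\begin{theorem}\label{thm:general}
Let $X=G/P$ be any flag variety over an algebraically closed field. Let
$f\colon X\to Y$ be a separable surjective morphism onto a smooth projective
variety of dimension $n$ and Picard number one. Then either $Y\simeq\PP^n$, or
$Y\simeq G/Q$ for a reduced parabolic subgroup $Q\supset P$ and $f$ is the
natural projection.
\end{theorem}

For Theorem \ref{thm:main} we pull back to $X$ the rational curves of minimal
degree through a point $y\in Y$. Take a connected component of the preimage,
passing through $x\in f^{-1}(y)$. A dimension count shows that these curves
sweep out a union of Schubert varieties for the stabiliser $P_x$. If
$\deg f\geq 2$ they meet the ramification divisor, so they also pass through a
second point $x'\in f^{-1}(y)$. Their locus is then stable under $P_x$ and
$P_{x'}$, and these two groups generate $G$. Thus the minimal curves through $y$
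cover $Y$. In characteristic zero one could now quote \cite{CMS02}. Instead we
apply the same count to the curves that are not very free, and find that there
are none. This puts us in the situation of Mori \cite{Mor79}.

If $X$ has higher Picard number the two stabilisers need not generate $G$. We
then show that the loci are fibres of projections $G/P\to G/Q$, and we use the
Galois closure of $f$ to descend such a projection to $Y$.

Some of the ingredients are classical. Comparing the vector fields of $X$ with
the trivial factors of $T_Y$ on a rational curve goes back to
\cite{Laz84,PS89,HM99}. Pairs of points on one component of the preimage of a
minimal curve are used in \cite[\S4]{HM04}. The new point is the passage to
Schubert varieties in Proposition \ref{prop:schubert}, which gives invariance
under the group $P_x$ and not merely under its Lie algebra.

\section{Notation and basic facts}

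We work over an algebraically closed field of arbitrary characteristic.
Varieties are integral. A surjective morphism is \emph{separable} if the
extension of function fields is separable. For rational curves we refer to
\cite{Kol96,Deb01}, and for algebraic groups to \cite{Jan03}.

A \emph{flag variety} is a quotient $X=G/P$, where $G$ is a connected semisimple
group and $P$ is a reduced parabolic subgroup. All subgroups and stabilisers are
taken reduced. We write $P_x$ for the stabiliser of $x\in X$, and
$\fp_x\subset\fg$ for the Lie algebras of $P_x\subset G$. Elements of $\fg$
define vector fields on $X$, and evaluation at $x$ gives
$\fg/\fp_x\simeq T_{X,x}$.

A \emph{projection} is one of the finitely many maps $G/P\to G/Q$ with
$P\subset Q\subset G$. Its fibres are irreducible, and any one of them
determines $Q$. The Picard number of $X$ is one if and only if $P$ is a maximal
proper parabolic subgroup. The divisor $-K_X$ is ample, effective divisors on
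$X$ are nef, and every nef line bundle is the pullback of an ample line bundle
by a projection \cite[II.4]{Jan03}.

\begin{lemma}\label{lem:flag}
Let $X$ be a flag variety and $x,z\in X$.
\begin{enumerate}
\item The group $P_x$ has finitely many orbits. The codimension of $P_x\cdot z$
in $X$ equals the codimension of $\fp_x+\fp_z$ in $\fg$.
\item If a closed subgroup $K\subset G$ contains $P_x$, then $K\cdot x$ is a
fibre of a projection and $K$ is its stabiliser. If $K$ also contains $P_z$,
then $z\in K\cdot x$.
\item A non-empty finite set $S\subset X$ lies in a smallest fibre of a
projection. The stabiliser of this fibre is generated by the groups $P_s$ with
$s\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Bruhat decomposition there are finitely many orbits, and $P_x\cap P_z$
contains a maximal torus. The space $\fp_x\cap\fp_z$ is the sum of the Lie
algebra of this torus and the common root spaces. The corresponding root
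subgroups lie in $P_x\cap P_z$, so $\dim(P_x\cap P_z)=\dim(\fp_x\cap\fp_z)$.
Hence $\dim P_x\cdot z=\dim(\fp_x+\fp_z)-\dim\fp_z$, which gives (1).

In (2) the group $K$ is parabolic, whence the first assertion. A Borel subgroup
of $P_x$ and a Borel subgroup of $P_z$ are conjugate in $K$, and a Borel
subgroup has exactly one fixed point on $X$. Thus $z\in K\cdot x$.

For (3), let $K$ be the closed subgroup generated by the $P_s$. By (2) it has an
orbit that contains $S$ and is a fibre of a projection. Any fibre of a
projection containing $S$ is stable under all the $P_s$, so it contains this
orbit.
\end{proof}

\begin{example}\label{ex:inseparable}
Separability cannot be dropped. The Frobenius morphism of $X$ is not an
isomorphism, and the target need not even be abstractly isomorphic to $X$. In
characteristic two, a smooth quadric of odd dimension $n\geq 3$ maps purely
inseparably onto $\PP^n$ by projection from its nucleus. The Frobenius morphism
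of the quadric factors through this map, so the quadric is an image of $\PP^n$.
See \cite{Mac23} for further examples, discussed there in connection with
Lazarsfeld's problem.
\end{example}

\section{Finite morphisms}

Both theorems will follow from the next statement, which we prove in this
section.

\begin{theorem}\label{thm:finite}
Let $X$ be a flag variety of dimension $n\geq 2$. Let $f\colon X\to Y$ be a
finite separable morphism of degree at least two onto a smooth projective
variety of Picard number one. Then $Y\simeq\PP^n$.
\end{theorem}

We keep these assumptions throughout the section. Note that $f$ is flat. Let
$R\subset X$ be the zero divisor of $\det(\dd f)$, and set $B=f(R)$. The variety
$Y$ is separably unirational, hence separably rationally connected. By a theorem
of Koll\'ar it is therefore simply connected \cite[Cor.~3.6]{Deb03}, so
$R\neq 0$. Since $f^*(-K_Y)=-K_X+R$ is ample, $Y$ is Fano. Degrees of curves in
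$Y$ are taken with respect to $-K_Y$.

\subsection{Rational curves and the case of Picard rank 1}

For a morphism $c\colon\PP^1\to Y$ we set
\[
q(c)=h^0(\PP^1,c^*\Omega_Y).
\]
If $c$ is free, i.e.\ if $c^*T_Y$ is globally generated, then $q(c)$ is the
number of trivial summands of $c^*T_Y$.

\begin{lemma}\label{lem:curve}
Let $c\colon\PP^1\to Y$ be a non-constant morphism whose image is not contained
in $B$. Then $c$ is free and $X\times_Y\PP^1$ is a reduced curve. Let $C$ be a
connected component of this curve, with its natural maps $u\colon C\to X$ and
$v\colon C\to\PP^1$.
\begin{enumerate}
\item If $u(C)$ meets $R$, then $\deg v\geq 2$.
\item For all $x,z\in u(C)$, the orbit $P_x\cdot z$ has codimension at least
$q(c)$ in $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $v$ is finite and flat, and it is \'etale exactly outside $u^{-1}(R)$.
Thus $C$ is Cohen--Macaulay and generically reduced, hence reduced. A finite
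flat map of degree one is an isomorphism, which proves (1).

For $\omega\in H^0(\PP^1,c^*\Omega_Y)$ and $\xi\in\fg$, the pairing
\[
\lambda(\omega)(\xi)=\langle v^*\omega,\ u^*\dd f(\xi)\rangle
\]
is a regular function on the connected reduced projective curve $C$, so it is a
constant. This defines a linear map
$\lambda\colon H^0(\PP^1,c^*\Omega_Y)\to\fg^*$. At a general point of $C$ the
vectors $\dd f(\xi)$ span the tangent space of $Y$, so $\lambda$ is injective.

If $\omega$ has a zero, then $\lambda(\omega)=0$ and hence $\omega=0$. Therefore
$c$ is free. If $z\in u(C)$ and $\xi\in\fp_z$, then $\xi$ vanishes at $z$, so
$\lambda(\omega)(\xi)=0$. Thus the image of $\lambda$, which has dimension
$q(c)$, annihilates $\fp_x+\fp_z$. Now (2) follows from Lemma
\ref{lem:flag}(1).
\end{proof}

\begin{lemma}\label{lem:family}
Let $U\to T$ be a $\PP^1$-bundle over a variety. Let $e\colon U\to Y$ be a
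morphism that maps every fibre onto a curve not contained in $B$. Let $D$ be a
connected component of $X\times_YU$ that contains a section over $T$, and denote
by $u\colon D\to X$ the natural map. Then the fibres $D_t$ of $D\to T$ are
connected. If a projection contracts $u(D_t)$ for one $t\in T$, it does so for
every $t\in T$.
\end{lemma}

\begin{proof}
The morphism $D\to T$ is proper and flat, and its fibres are reduced by Lemma
\ref{lem:curve}. The finite part of its Stein factorisation is therefore \'etale
\cite[7.8.10]{EGA3}. It is connected and has a section, so it is an isomorphism.
For the last assertion, pull back an ample line bundle by the projection. Its
degree on $D_t$ does not depend on $t$, and it is zero exactly when $u(D_t)$ is
contracted.
\end{proof}

Let $r+1$ be the least degree of a non-constant morphism $\PP^1\to Y$ whose
image is not contained in $B$. Such morphisms exist because $X$ is covered by
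rational curves. Those of degree $r+1$ are free and birational onto their image.

Let $y\in Y\setminus B$ be a point on such a curve. Let $H$ be an irreducible
component of the space of morphisms $c$ of degree $r+1$ with $c(0)=y$. It is
smooth of dimension $r+1$. Dividing $H$ and $H\times\PP^1$ by $\Aut(\PP^1,0)$
gives a $\PP^1$-bundle $U\to M$ with a section $\sigma\subset U$, and a morphism
\[
e\colon U\to Y,\qquad e(\sigma)=y.
\]
By the minimality of the degree, $M$ is proper \cite[II.2.14, II.2.16]{Kol96}.
We call $e$ a \emph{minimal family} at $y$, and we write $q(m)=q(c)$ if $m\in M$
is the class of $c$. The following properties are standard.
\begin{enumerate}
\item[(M1)] The varieties $M$ and $U$ are smooth, of dimension $r-1$ and $r$.
\item[(M2)] The map $e$ is finite over $Y\setminus\{y\}$. Otherwise
bend-and-break \cite[Prop.~3.2]{Deb01} gives a rational curve of smaller degree
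through $y$.
\item[(M3)] At a point of $U_m\setminus\sigma$ the differential of $e$ has rank
$n-q(m)$. Indeed its image is that of the evaluation map
$H^0(\PP^1,c^*T_Y(-1))\to c^*T_Y(-1)|_t$.
\item[(M4)] We have $q(m)\geq n-r$. Indeed $\dd c\neq 0$, so one of the $n-q(m)$
positive summands of $c^*T_Y$ has degree at least two, and $r+1\geq n-q(m)+1$.
\end{enumerate}

A \emph{lift} of the minimal family is a connected component $D$ of
$X\times_YU$, with its maps $u\colon D\to X$ and $v\colon D\to U$. The map $v$
is finite, flat and generically \'etale. Since $f$ is \'etale over $y$, we have
$v^{-1}(\sigma)=S_D\times\sigma$ for a subset $S_D\subset f^{-1}(y)$ with
$\deg v$ elements. So Lemma \ref{lem:family} applies: the curves $D_m$ are
connected, and each $u(D_m)$ contains $S_D$. In particular a projection that
contracts one curve $u(D_m)$ contracts all of $u(D)$. We set
\[
K_D=\langle P_x : x\in S_D\rangle\subset G.
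\]

\begin{proposition}\label{prop:schubert}
Let $D$ be a lift of a minimal family. Let $T\subset M$ be a closed subvariety
such that
\[
q(m)\geq n-1-\dim T\qquad\text{for all } m\in T.
\]
Let $\Sigma\subset X$ be the image of an irreducible component of $D\times_MT$.
Then $\dim\Sigma=\dim T+1$, and $\Sigma$ is the closure of a $P_x$-orbit for
every $x\in S_D$. In particular $\Sigma$ is stable under $K_D$.

The hypothesis always holds for $T=M$.
\end{proposition}

\begin{proof}
By flatness the component dominates $U_T=U\times_MT$, so $f(\Sigma)=e(U_T)$. By
(M2) this variety has dimension $\dim T+1$, and so has $\Sigma$.

Fix $x\in S_D$. Every $z\in\Sigma$ lies on a connected curve $u(D_m)$ with
$m\in T$, and this curve contains $x$. By Lemma \ref{lem:curve}(2),
\[
\dim P_x\cdot z\leq n-q(m)\leq\dim T+1=\dim\Sigma.
\]
As there are finitely many orbits, one of them contains a dense open subset of
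$\Sigma$. Its closure is irreducible, contains $\Sigma$, and has dimension at
most $\dim\Sigma$. So it equals $\Sigma$. The last assertion is (M4).
\end{proof}

The next statement is the final step of Mori's proof of Hartshorne's conjecture
\cite{Mor79}, see also \cite[V.3]{Kol96}. We recall the argument to make clear
that it uses a single minimal family.

\begin{proposition}\label{prop:mori}
Assume that $r=n$ and that there is a minimal family with $q(m)=0$ for all
$m\in M$. Then $Y\simeq\PP^n$.
\end{proposition}

\begin{proof}
For every $c\in H$ we have $c^*T_Y\simeq\sO(2)\oplus\sO(1)^{\oplus n-1}$. Hence
$c$ is an immersion with normal bundle $N\simeq\sO(1)^{\oplus n-1}$. Let
$\tau\colon M\to\PP^{n-1}$ send a curve to its tangent direction at the marked
point. The differential of $\tau$ is the evaluation $H^0(N(-1))\to N(-1)|_0$,
which is bijective. So $\tau$ is \'etale and proper, hence an isomorphism.

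The normal bundle of $\sigma$ in $U$ is $\tau^*\sO(-1)$. Since
$H^1(\PP^{n-1},\sO(1))=0$, the bundle $U$ is the blow-up of $\PP^n$ in a point,
with exceptional divisor $\sigma$. Thus $e$ factors through a finite morphism
$\PP^n\to Y$, which by (M3) is \'etale outside that point. By purity of the
branch locus it is \'etale. It is an isomorphism because $Y$ is simply
connected.
\end{proof}

\begin{corollary}\label{cor:generate}
If $K_D=G$ for some lift $D$ of a minimal family, then $Y\simeq\PP^n$.
\end{corollary}

\begin{proof}
Proposition \ref{prop:schubert} with $T=M$ gives a $G$-stable subvariety of $X$
of dimension $r$. Hence $r=n$.

Suppose that the closed set $M_1=\{m\in M: q(m)\geq 1\}$ is not empty. By (M3)
its preimage in $U\setminus\sigma$ is the zero locus of the Jacobian determinant
of $e$. So $M_1$ has codimension at most one in $M$, and it contains a closed
subvariety $T$ of dimension $n-2$. Proposition \ref{prop:schubert} applies to
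$T$ and gives a $G$-stable divisor in $X$, which is absurd. Thus $M_1$ is empty,
and we conclude by Proposition \ref{prop:mori}.
\end{proof}

\begin{corollary}\label{cor:rankone}
Theorem \ref{thm:finite} holds if $X$ has Picard number one.
\end{corollary}

\begin{proof}
Let $D$ be any lift of a minimal family. The divisor $R$ is ample, so it meets
$u(D_m)$. By Lemma \ref{lem:curve}(1) the set $S_D$ has at least two elements.
The only fibres of projections are the points and $X$ itself, so $K_D=G$ by
Lemma \ref{lem:flag}(3). Corollary \ref{cor:generate} applies.
\end{proof}

\subsection{Case of higher Picard rank}

We now allow $X$ to have any Picard number. We will change the base point of a
minimal family as follows. Let $w\in U_m$ be a point with $e(w)\notin B$. If we
parametrise $U_m$ so that $w$ is the origin, this curve belongs to a minimal
family $e'\colon U'\to Y$ at $e(w)$. For each lift $D$ of $e$, the curve $D_m$
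is a fibre of a unique lift $D'$ of $e'$, and $S_{D'}=u(v^{-1}(w))$. We say that
$e'$ and $D'$ are obtained by \emph{moving the base point to $w$}.

\begin{lemma}\label{lem:fibre}
Let $D$ be a lift of a minimal family such that $\deg v\geq 2$. Then $u(D)$ is a
fibre of a projection. If $D'$ is obtained by moving the base point to a general
$w\in U$, then $K_{D'}$ is the stabiliser of this fibre.
\end{lemma}

\begin{proof}
Set $U^\circ=e^{-1}(Y\setminus B)$, so that $v$ is \'etale over $U^\circ$. For a
given projection, the condition that it contracts the finite set $u(v^{-1}(w))$
is closed in $w\in U^\circ$. Hence there is a projection $\pi\colon X\to X'$
such that, for general $w$, the smallest fibre containing $u(v^{-1}(w))$ is a
fibre of $\pi$. By Lemma \ref{lem:flag}(3) its stabiliser is $K_{D'}$. Since
$\deg v\geq 2$, the fibres of $\pi$ have dimension $s>0$.

The map $\pi\circ u$ descends to $U^\circ$ by \'etale descent. The image of the
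reduced scheme $D$ in $U\times X'$ is therefore finite and birational over the
smooth variety $U$. So $\pi\circ u=\psi\circ v$ for a morphism
$\psi\colon U\to X'$.

Let $\Sigma$ be the image in $X$ of an irreducible component $D_0$ of $D$. It
has dimension $r$.

\smallskip
\emph{Step 1. We have $\dim\pi(\Sigma)\leq r-s$.}
Fix $x\in S_D$. Let $d\in D_0$ be general, and set $z=u(d)$ and $w=v(d)$. By
Proposition \ref{prop:schubert} the orbit $P_x\cdot z$ is dense in $\Sigma$.

Move the base point to $w$. Then $K_{D'}$ is the stabiliser of $\pi(z)$. The
point $x$ lies in the image of $D'$, which by Proposition \ref{prop:schubert} is
$K_{D'}$-stable of dimension $r$. Hence $\dim K_{D'}\cdot x\leq r$. Computing
the dimension of the $G$-orbit of $(x,\pi(z))$ in $X\times X'$ in two ways, we
get
\[
n+\dim P_x\cdot\pi(z)=(n-s)+\dim K_{D'}\cdot x\leq n-s+r.
\]
Since $P_x\cdot\pi(z)$ is dense in $\pi(\Sigma)$, this proves the claim.

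\smallskip
\emph{Step 2. The map $\psi$ is constant.}
Let $A$ and $L$ be ample line bundles on $X'$ and $Y$. Both $\psi^*A$ and $e^*L$
are trivial on $\sigma$, and the kernel of $\Pic U\to\Pic\sigma$ is infinite
cyclic. So $\psi^*A^{\otimes a}\simeq e^*L^{\otimes b}$ for some integers $a>0$
and $b\geq 0$. On $D$ this gives
\[
u^*\pi^*A^{\otimes a}\simeq u^*f^*L^{\otimes b}.
\]
By Step 1 the variety $\Sigma$ contains a curve contracted by $\pi$. Since
$f^*L$ is ample, we get $b=0$. Hence $\psi$ is constant.

\smallskip
Thus $u(D)$ lies in a fibre of $\pi$, and $r\leq s$. Step 1 gives $s\leq r$, so
$u(D)$ is the whole fibre.
\end{proof}

\begin{lemma}\label{lem:leaves}
Let $\pi$ be a projection, and assume that one of its fibres is the image $u(D)$
of a lift of a minimal family. Let $F$ be a general fibre of $\pi$. Then every
irreducible component of $f^{-1}(f(F))$ is a fibre of some projection.
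\end{lemma}

\begin{proof}
Note that the fibres of $\pi$ have dimension $r$.

\smallskip
\emph{Step 1. A general fibre of $\pi$ is the image of a lift.}
Let $\mathcal H\subset\Hom(\PP^1,Y)$ be the open set of morphisms $c$ of degree
$r+1$ with $c(0)\notin B$. They are free, so evaluation at $0$ is a smooth map
$\mathcal H\to Y$. Choose $c$ in the given minimal family and $x\in S_D$. Let
$T$ be the connected component of $\mathcal H\times_YX$ that contains $(c,x)$.
It is smooth over $X$, hence dominates $X$.

Apply Lemma \ref{lem:family} to the family $\PP^1\times T\to Y$ and the
tautological section. For every $(c_1,x_1)\in T$, it shows that $\pi$ contracts
the connected component of the preimage of $c_1$ through $(x_1,0)$. The
corresponding lift of the minimal family of $c_1$ is therefore mapped into the
fibre of $\pi$ through $x_1$. Its image has dimension $r$, so it is this fibre.

\smallskip
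\emph{Step 2. Conclusion.}
By Step 1 we may assume that $F=u(D)$, so $f(F)=e(U)$. Let $\Sigma$ be an
irreducible component of $f^{-1}(f(F))$. It dominates $f(F)$ because $f$ is
flat. Let $z\in\Sigma$ be general. Then $f(z)\notin B$, and $z$ lies on no other
component. Choose $w\in U$ with $e(w)=f(z)$, and move the base point to $w$.

One fibre of $D'$ is mapped into $F$, so all of $D'$ is mapped into $F$. Hence
$e'(U')\subset f(F)$. Now take an irreducible component of $X\times_YU'$ that
contains the section $\{z\}\times\sigma'$. By Proposition \ref{prop:schubert}
its image in $X$ is $P_z$-stable of dimension $r$. This image contains $z$ and
lies in $f^{-1}(f(F))$, so it is $\Sigma$.

Thus the stabiliser of $\Sigma$ contains $P_z$ for general $z\in\Sigma$. By
Lemma \ref{lem:flag}(2) all these points lie in one closed orbit of the
stabiliser, and this orbit is a fibre of a projection. So it equals $\Sigma$.
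\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Fix a minimal family. Since $Y$ has Picard number one, its curves meet $B$. By
Lemma \ref{lem:curve}(1) there is a lift $D$ with $\deg v\geq 2$. By Lemma
\ref{lem:fibre} the image $F=u(D)$ is a fibre of a projection
$\pi\colon X\to X'$, and it has dimension $r$. If $r=n$, the same lemma gives a
lift $D'$ with $K_{D'}=G$, and we conclude by Corollary \ref{cor:generate}. So
assume that $r<n$; we will derive a contradiction.

Let $p\colon\widetilde X\to X$ be the normalisation of $X$ in a Galois closure
of $f$, and let $\Gamma$ be the Galois group of $g=f\circ p$. Denote by
$\mathcal C$ the set of irreducible curves in $\widetilde X$ that are contracted
by $\pi\circ p$. It is not empty, since $r\geq 1$.

\smallskip
\emph{Step 1. For every $\gamma\in\Gamma$ there is a projection $\pi_\gamma$,
with fibres of dimension $r$, such that $\pi_\gamma\circ p\circ\gamma$ contracts
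exactly the curves in $\mathcal C$.}

Let $\widetilde\pi\colon\widetilde X\to S$ be the fibration in the Stein
factorisation of $\pi\circ p$. Its fibres are connected of dimension $r$. A
general fibre $\widetilde F$ is irreducible, because $\widetilde X$ is normal,
and $p(\widetilde F)$ is a general fibre of $\pi$. The variety
$p(\gamma\widetilde F)$ is an irreducible component of
$f^{-1}(f(p(\widetilde F)))$. By Lemma \ref{lem:leaves} it is a fibre of a
projection $\pi_\gamma$.

So $\pi_\gamma\circ p\circ\gamma$ contracts one fibre of $\widetilde\pi$. By the
rigidity lemma \cite[Lemma 1.6]{KM98} it contracts all of them. Its own fibres
have dimension $r$, so each is a finite union of fibres of $\widetilde\pi$. This
proves the claim.

\smallskip
\emph{Step 2. If $\gamma$ fixes a prime divisor $E\subset\widetilde X$
pointwise, then $\pi_\gamma=\pi$.}

The fibres of both projections have dimension $r$, so it suffices to show that
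$\pi_\gamma$ contracts one fibre of $\pi$.

\emph{1st case: $p(E)$ does not meet $F$.} Then the prime divisor $p(E)$ does
not dominate $X'$, so it is a union of fibres of $\pi$. Let $F_0$ be one of
them, and let $E_0\subset E$ be a subvariety that maps onto $F_0$. By Step 1 the
map $\pi_\gamma\circ p\circ\gamma$ contracts $E_0$. Since $\gamma$ is the
identity on $E_0$, the projection $\pi_\gamma$ contracts $F_0$.

\emph{2nd case: $p(E)$ meets $F$.} As $F=u(D)$, there are $m\in M$ and
$d\in D_m$ with $u(d)\in p(E)$. Lift $d$ to a point of
$\widetilde X\times_YU_m$ whose first coordinate lies in $E$, and let
$\widetilde C$ be the connected component through this point. The point is fixed
by $\gamma$, so $\gamma\widetilde C=\widetilde C$. The finite map $p$ is
universally open because $X$ is normal. Hence $\widetilde C$ maps onto the
connected curve $D_m$.

The image of $\widetilde C$ in $\widetilde X$ is thus a $\gamma$-stable union of
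curves in $\mathcal C$, and $p$ maps it onto $u(D_m)$. By Step 1 the projection
$\pi_\gamma$ contracts $u(D_m)$. Therefore it contracts $u(D)=F$.

\smallskip
\emph{Step 3. Conclusion.}
Let $\Gamma_0\subset\Gamma$ be the normal subgroup generated by the elements
that fix a prime divisor pointwise. The cover $\widetilde X/\Gamma_0\to Y$ is
\'etale in codimension one, hence \'etale by purity. As $Y$ is simply connected,
$\Gamma_0=\Gamma$. By Steps 1 and 2 the generators of $\Gamma_0$ preserve
$\mathcal C$, so $\Gamma$ preserves $\mathcal C$.

Since $\dim X'=n-r>0$, we can choose a non-zero effective divisor $A$ on $X'$.
Set $N=p^*\pi^*A$. The divisor $g_*N$ on $Y$ is effective and non-zero, hence
ample. Therefore
\[
g^*g_*N=\sum_{\gamma\in\Gamma}\gamma^*N
\]
is ample. But it has degree zero on every curve in $\mathcal C$, a
contradiction.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:general}}

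\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $L$ be an ample line bundle on $Y$. The nef line bundle $f^*L$ is the
pullback of an ample line bundle by a projection $\pi\colon X\to G/Q$. Hence $f$
contracts the fibres of $\pi$. Since $\pi_*\sO_X=\sO_{G/Q}$, we have
$f=f'\circ\pi$ for a finite morphism $f'\colon G/Q\to Y$. It is separable,
because a subextension of a separable extension is separable. There are three
cases.
\begin{itemize}
\item If $\deg f'=1$, then $f'$ is an isomorphism because $Y$ is normal.
\item If $n=1$, then $G/Q\simeq\PP^1$, and $Y\simeq\PP^1$ by L\"uroth's theorem.
\item Otherwise $Y\simeq\PP^n$ by Theorem \ref{thm:finite}.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Pullback by $f$ is injective on numerical classes of divisors, so $Y$ has Picard
number one. The only projection of $X$ with a target of positive dimension is
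the identity, so the statement follows from Theorem \ref{thm:general}. Only the
case of Theorem \ref{thm:finite} proved in Corollary \ref{cor:rankone} is used
here.
\end{proof}

\begin{remark}
In positive characteristic a projective homogeneous variety can have non-reduced
stabilisers. By Maccan's classification \cite[Thm.~1]{Mac23}, every such variety
with Picard group $\mathbb Z$ is nevertheless isomorphic to a flag variety in
our sense, except for one fivefold of type $G_2$ in characteristic two. So
Theorem \ref{thm:main} covers all the others. We do not know whether it holds
for this fivefold. Our method also says nothing about inseparable morphisms:
the map $\lambda$ in Lemma \ref{lem:curve} need not be injective for them.
\end{remark}

\end{document}
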